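\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CONGEST}{\textsf{CONGEST}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\cH}{\mathcal{H}}

\title{Constant-Factor Approximation of Minimum Vertex Cuts\\ in the \CONGEST{} Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The vertex connectivity $\kappa$ of a network is the least number of vertices whose failure disconnects it. In the \CONGEST{} model, the known exact algorithms pay a polynomial in $\kappa$ in their number of rounds. For arbitrary $\kappa$, the best approximation ratio obtained in $\tO(D+\sqrt n)$ rounds has been the $O(\log n)$ of Censor-Hillel, Ghaffari and Kuhn [PODC 2014], which applies to unweighted networks.

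We give a randomized algorithm that finds, in $\tO(D+\sqrt n)$ rounds, a vertex cut within a factor $41$ of the minimum, whatever the value of $\kappa$. It also handles vertex weights, a case raised as open by Jiang and Mukhopadhyay [STOC 2023]. With weights, any polynomial approximation needs $\tilde\Omega(\sqrt n)$ rounds on networks of logarithmic diameter, so the round complexity is tight up to polylogarithmic factors. On a PRAM, the same algorithm has near-linear work and polylogarithmic depth.

As in the distributed treewidth algorithm of Jauregui, Li, Montealegre and Todinca, whose layered graph we adapt, separators are handled through undirected connectivity between contracted pieces, with no directed reachability. Our main technical tool either finds a light cut, or builds a hypergraph on the pieces in which the minimum cut has size $O(\log n)$.
\end{abstract}

\section{Introduction}

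\subsection{Vertex Connectivity}

Let $G=(V,E)$ be a connected graph that is not complete, with $n$ vertices, $m$ edges, and positive integer vertex weights $c(v)\le \operatorname{poly}(n)$. A \emph{vertex cut} is a set $X\subseteq V$ such that $G-X$ is disconnected. We write $\kappa$ for the minimum weight $c(X)$ of a vertex cut. With unit weights, $\kappa$ is the \emph{vertex connectivity} of $G$, the basic measure of how many node failures a network survives.

Sequentially, vertex connectivity can be computed in time $m^{1+o(1)}$, by a reduction to maximum flow~\cite{LNPSY21,CKLPGS22}. The weighted problem can be approximated within $1+\eps$ in the same time~\cite{Q25}. Both results rest on flow algorithms that have no fast distributed counterpart.

\subsection{Distributed Computing and the Size of the Cut}

In the \CONGEST{} model the graph $G$ is the communication network, and its diameter is denoted by $D$. The benchmark for global problems is $\tO(D+\sqrt n)$ rounds, where $\tO$ hides polylogarithmic factors in $n$. For \emph{edge} cuts the benchmark was reached first with ratio $2+\eps$~\cite{GK13}, and later exactly~\cite{DEMN21}, even with weights.

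For vertex cuts it has been reached in two situations, both unweighted. The first is when $\kappa$ is small. Parter and Petruschka~\cite{PP22} find cuts of size at most two in $\tO(D)$ rounds, and Jiang and Mukhopadhyay~\cite{JM23} find a minimum cut in $\kappa^3\cdot\tO(D+\sqrt n)$ rounds. The second is when a logarithmic error is acceptable: Censor-Hillel, Ghaffari and Kuhn~\cite{CGK14} approximate $\kappa$ within $O(\log n)$.

Each approach has a built-in limit. The algorithm of~\cite{JM23} builds disjoint paths one at a time. The algorithm of~\cite{CGK14} packs connected dominating sets, and there are $\kappa$-connected graphs in which such packings have size only $O(\kappa/\log n)$. Among their open problems, Jiang and Mukhopadhyay list sublinear-round algorithms for large $\kappa$, and any progress on minimum-weight vertex cuts in distributed models. This leaves the following question.

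\begin{quote}
Can a network find a vertex cut within a constant factor of the minimum in $\tO(D+\sqrt n)$ rounds, for every value of $\kappa$ and in the presence of weights?
\end{quote}

\subsection{Our Results}

We answer this question positively.

\begin{theorem}\label{thm:main}
There is a randomized \CONGEST{} algorithm that, given a connected non-complete network with polynomially bounded vertex weights, finds with high probability a vertex cut of weight at most $41\kappa$ in $\tO(D+\sqrt n)$ rounds.
\end{theorem}

At the end, every vertex knows whether it belongs to the cut. To our knowledge, this is the first constant-factor approximation in a sublinear number of rounds for all $\kappa$, already with unit weights. We know of no earlier sublinear-round approximation for the weighted problem. In the weighted case the bound cannot be improved, by a routine reduction from~\cite{DHK12}.

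\begin{proposition}\label{prop:lower}
For every $\alpha\le\operatorname{poly}(n)$, finding with high probability a vertex cut of weight at most $\alpha\kappa$ requires $\tilde\Omega(\sqrt n)$ rounds in \CONGEST{}, on weighted networks of diameter $O(\log n)$.
\end{proposition}

Our algorithm only uses exchanges between neighbors, aggregations and spanning forests. It therefore parallelizes directly.

\begin{theorem}\label{thm:pram}
A vertex cut of weight at most $41\kappa$ can be found with high probability on a PRAM, with $\tO(m)$ work and polylogarithmic depth.
\end{theorem}

Read as a sequential algorithm, this improves the ratio $O(\log n)$ that~\cite{CGK14} obtains in time $\tO(m)$. We did not optimize the constant $41$. Our method does not reach $1+\eps$, and it does not settle the exact problem for large $\kappa$.

\subsection{Structure of the Paper}

Section~\ref{sec:overview} presents the ideas, Section~\ref{sec:related} places them in the literature, and Section~\ref{sec:prelim} recalls the tools we use. Section~\ref{sec:terminals} reduces the problem to short walks between terminals. Section~\ref{sec:hyper} builds the hypergraph. Section~\ref{sec:merge} uses it to prove Theorems~\ref{thm:main} and~\ref{thm:pram}. Proposition~\ref{prop:lower} is proved in Section~\ref{sec:lower}, and Section~\ref{sec:conclusion} lists open questions.

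\section{Overview of our techniques}\label{sec:overview}

We guess a value $\lambda$ slightly above $\kappa$, and look for a cut of weight $O(\lambda)$. Fix a minimum cut $X$, which the algorithm does not know.

\subsection{Connectivity between contracted pieces}

Jauregui, Li, Montealegre and Todinca~\cite{JLMT} compute $(s,t)$-separators of size $q$ as a step towards a distributed version of Courcelle's theorem. The textbook method needs reachability in a directed residual graph, which is expensive. They instead contract connected pieces of the network, called bridges, and gain one unit of connectivity at a time through undirected connectivity computations between the pieces. All long-range communication is done by part-wise aggregation, and pieces that overlap are placed in different layers of an auxiliary graph. The cost is polynomial in $q$.

Our method resembles theirs and adapts their layered graph, although we do not call their algorithm. Our pieces are \emph{groups} of vertices that $X$ does not separate. We also spend one undirected connectivity computation per unit of connectivity. The difficulty is that $\kappa$ may be polynomial in $n$, so we must first produce an instance in which $q=O(\log n)$.

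For edge cuts, sampling the edges would do this~\cite{K99}. Sampling the vertices does not. If two cliques are joined by a matching of size $\kappa$ and each vertex is kept with probability $p$, only about $p^2\kappa$ matching edges survive. Vertices that are useful only together must be sampled together, so we have to discover them first.

\subsection{Terminals and short walks}

If some neighborhood has weight $O(\lambda)$, it is the desired cut. Otherwise, we sample a set $T$ of \emph{terminals} that misses $X$ with constant probability. We do it in such a way that every vertex has a path of length $O(\log n)$ to $T$, even after the deletion of non-terminals of total weight $36\lambda$.

This robustness makes the problem local. Suppose that a cheap fractional cut blocks all \emph{short} walks from one group of terminals to the others. We show that its large entries form a true vertex cut. Thus we only need flows along walks of logarithmic length, and these can be approximated in polylogarithmically many iterations.

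\subsection{Walks and hubs}

Let there be $\nu$ groups. We pack short walks between different groups. If the packing has value above $\lambda\nu$, we sample walks from it, and each sampled walk becomes an edge between two groups.

The packing may be much smaller even when no light cut exists. This happens, for instance, when all groups are attached to the same few vertices. In that case the dual solution exposes a light set of \emph{hubs}, and gives most groups a private territory. A second flow goes from each group through its territory to the hubs, and every group may use the full capacity of every hub. If this flow is small, the two duals combine into a light cut around one group. If it is large, the hubs must be shared. We then sample hubs, and each becomes a hyperedge joining the groups that reach it.

\subsection{Merging groups}

In both cases we get a hypergraph on the groups in which $X$ is crossed by at most $q=O(\log n)$ hyperedges, while $\sum_e(|e|-1)$ exceeds $q\nu$ by a constant factor. We peel off $q$ spanning forests. This removes all crossings of $X$, and leaves enough hyperedges to merge a constant fraction of the groups. The two sides of $X$ are never merged, so within $O(\log n)$ phases the algorithm must stop with a cut.

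\section{Other Related Work}\label{sec:related}

The bridge graph of~\cite{JLMT} goes back to Khuller and Schieber~\cite{KS91}. On a PRAM, Jiang and Yun~\cite{JY25} compute vertex connectivity with work $\tO(m)\operatorname{poly}(\kappa)$ and depth $\operatorname{poly}(\kappa,\log n)$. Haeupler, Jiang, Long, Saranurak and Wang~\cite{HJLSW25} approximate vertex-capacitated flows within $1+\eps$, with work $m^{1+o(1)}$ and depth $n^{o(1)}$. Parallel and distributed reductions from global to $(s,t)$ vertex connectivity are given in~\cite{BJMY25}.

Several of our ingredients adapt known ones. Contracting what survives the removal of a sparse certificate is Matula's method for edge connectivity~\cite{M93,NI92}, which Ghaffari and Kuhn~\cite{GK13} combined with sampling in \CONGEST. Our peeling step is a hypergraph form of scan-first search~\cite{CKT93}; Chekuri and Xu~\cite{CX18} give sequential certificates and a Matula-type algorithm for hypergraphs. The flow routine of Lemma~\ref{lem:flow} is the parallel method for positive linear programs of Luby and Nisan~\cite{LN93} and Young~\cite{Y01}, applied to implicitly represented paths; see~\cite{HHS23} for related results on short flows. Territories are grown as in the rounding of node multiway cuts~\cite{GVY04}, and a hub with its walks resembles the spiders of Chuzhoy and Khanna~\cite{CK08}. Sampling terminals so that they miss the cut is also standard~\cite{LNPSY21}.

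The new parts are the robust choice of terminals with its rounding lemma (Section~\ref{sec:terminals}), and the construction of the hypergraph (Section~\ref{sec:hyper}).

\section{Preliminaries}\label{sec:prelim}

In the \CONGEST{} model, vertices have distinct $O(\log n)$-bit identifiers and work in synchronous rounds. In a round, $O(\log n)$ bits may cross each edge in each direction. Initially a vertex knows its identifier and its weight. Global sums and maxima, and in particular $n$, are obtained in $O(D)$ rounds. ``With high probability'' (w.h.p.) means with probability $1-n^{-a}$, for a constant $a$ of our choice.

We write $N(v)$ for the set of neighbors of $v$, and $N[v]=N(v)\cup\{v\}$. Hypergraphs may have repeated hyperedges. A \emph{pin} is a pair formed by a hyperedge and one of its nodes. A hyperedge \emph{crosses} a bipartition if it has nodes on both sides.

\subsection{Part-wise Aggregation and the Layered Graph}

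\begin{proposition}[\cite{GH16,HHW18,GZ22}]\label{prop:tools}
In a network with $n$ vertices and diameter $D$, each of the following tasks takes $\tO(D+\sqrt n)$ rounds.
\begin{enumerate}
\item Given disjoint connected vertex sets and an $O(\log n)$-bit value at each vertex, all vertices of each set learn the sum, or the minimum, of the values in the set.
\item Compute the connected components and a minimum spanning forest of a given edge-weighted subgraph.
\item Given a subforest with a root in each tree and a value on each edge, every vertex learns the sum of the values on its path to the root.
\end{enumerate}
\end{proposition}

On a PRAM, these tasks take near-linear work and polylogarithmic depth~\cite{J92}.

We use a variant of the layered graph of~\cite{JLMT}. The graph $G^j$ has $j$ \emph{copies} of each vertex of $G$, and two distinct copies are adjacent if their originals are equal or adjacent. It has $jn$ vertices and diameter at most $D$, and one of its rounds can be simulated by $O(j^2)$ rounds of $G$. Hence, for $j=\tO(1)$, Proposition~\ref{prop:tools} applies to $G^j$ with the same bound.

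\subsection{Poisson Variables}

A sum of independent Poisson variables is Poisson. If each of a Poisson number of items is kept independently with a fixed probability, the number of kept items is also Poisson. We use the following form of Bernstein's inequality.

\begin{fact}\label{fact:poisson}
If $Z$ is Poisson with mean at most $\mu$, and $0<a\le\mu$, then $\Pr[\,|Z-\mathbb{E}Z|>a\,]\le 2e^{-a^2/(4\mu)}$.
\end{fact}

\section{Terminals and Short Walks}\label{sec:terminals}

Sections~\ref{sec:terminals} to~\ref{sec:merge} describe one \emph{trial} of the algorithm, for a real parameter $1\le\lambda\le\operatorname{poly}(n)$. Our goal is the following statement.

\begin{proposition}\label{prop:trial}
A trial takes $\tO(D+\sqrt n)$ rounds. It outputs either nothing, or a vertex cut of weight at most $40.4\lambda$. If $\kappa\le\lambda$, it outputs a cut with probability at least $1/3$.
\end{proposition}

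We set $\sigma=36.4\lambda$ and $r=\lceil 4\ln(20n)\rceil$.

\subsection{Light Neighborhoods}

Call $v$ \emph{universal} if $N[v]=V$. If a non-universal vertex $v$ has $c(N(v))\le 40.4\lambda$, the trial outputs $N(v)$, which is a vertex cut. Otherwise, if a universal vertex has weight above $\lambda$, the trial stops with no output. This is harmless: a universal vertex lies in every vertex cut, so $\kappa>\lambda$.

Suppose that the trial continues. As $G$ is not complete, it has a non-universal vertex $u$. A universal vertex $v$ then satisfies $c(N(v))=c(V)-c(v)\ge c(N(u))-\lambda$. Therefore
\begin{equation}\label{eq:degree}
c(N(v))>39.4\lambda=\sigma+3\lambda\qquad\text{for every } v\in V.
\end{equation}

\subsection{Sampling the Terminals}

Let $A_0=V$. For $i=1,\dots,r$ we perform the following step.
\begin{enumerate}
\item Each $v\in A_{i-1}$ becomes a \emph{terminal}, independently, with probability $\min\{1,c(v)/(8\lambda)\}$.
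\item The set $A_i$ consists of the vertices $v\in A_{i-1}$ such that $N[v]$ contains no terminal and $c(N(v)\cap A_{i-1})\ge 3\lambda$.
\end{enumerate}
If $A_r\neq\emptyset$, the trial stops with no output. We denote by $T$ the set of terminals. Note that every non-terminal has weight less than $8\lambda$.

\begin{lemma}\label{lem:avoid}
Let $X\subseteq V$ be a fixed set with $c(X)\le\lambda$. With probability at least $0.38$, we have $A_r=\emptyset$ and $T\cap X=\emptyset$.
\end{lemma}

\begin{proof}
Draw in advance one coin for each vertex and each step. Consider the modified process that ignores the coins of $X$, so that no vertex of $X$ becomes a terminal. Let $A'_i$ be its sets.

Condition on $A'_{i-1}$. A vertex $v\in A'_{i-1}$ can stay in $A'_i$ only if its neighbors in $A'_{i-1}\setminus X$ weigh at least $2\lambda$ and none of them is selected. This has probability at most $e^{-1/4}$. Thus $\Pr[v\in A'_i]\le e^{-i/4}$, and $\Pr[A'_r\ne\emptyset]\le ne^{-r/4}\le 0.05$.

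The two processes coincide unless, for some $x\in X$ and some $i$, we have $x\in A'_{i-1}$ and the $i$th coin of $x$ succeeds. The sets $A'_i$ are independent of the coins of $X$. So this event has probability at most
\[
\sum_{x\in X}\frac{c(x)}{8\lambda}\sum_{i\ge1}e^{-(i-1)/4}\le\frac{1}{8(1-e^{-1/4})}<0.57 .\qedhere
\]
\end{proof}

From now on $A_r=\emptyset$. The \emph{level} of a vertex $v$ is the index $i$ with $v\in A_{i-1}\setminus A_i$. A \emph{descent} from a non-terminal $v$ is a path $v=v_1,\dots,v_j,t$, where $t\in T$ and $v_1,\dots,v_j$ are non-terminals of strictly decreasing levels. In particular, $j\le r$.

\begin{lemma}\label{lem:descent}
Let $Z\subseteq V\setminus T$ with $c(Z)\le\sigma$. Every vertex $v\notin T\cup Z$ has a descent that avoids $Z$.
\end{lemma}

\begin{proof}
We use induction on the level $i$ of $v$. If $v$ has a terminal neighbor, we are done. Otherwise $v$ left $A_{i-1}$ because $c(N(v)\cap A_{i-1})<3\lambda$. By~\eqref{eq:degree}, its neighbors of smaller level weigh more than $\sigma$. One of them lies outside $Z$. It is a non-terminal, and the induction hypothesis applies to it.
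\end{proof}

\subsection{From Short Walks to Vertex Cuts}

\begin{definition}
A \emph{grouping} is a partition of $T$ into \emph{groups}, such that adjacent terminals are in the same group. A \emph{link} of \emph{size} $j\ge1$ is a walk $t,v_1,\dots,v_j,t'$ in which $v_1,\dots,v_j$ are non-terminals and $t,t'$ are terminals of different groups. It \emph{starts} at the group of $t$.
\end{definition}

For $x\colon V\setminus T\to\mathbb{R}_{\ge0}$, let $\cost(x)=\sum_v c(v)x(v)$. The \emph{$x$-length} of a walk is the sum of $x$ over its non-terminals, counted with multiplicity.

\begin{lemma}\label{lem:round}
Let $S$ be a group in a grouping with at least two groups. Suppose that $\cost(x)\le\sigma/4$, and that every link of size at most $2r$ starting at $S$ has $x$-length at least $1$. Then $X'=\{v: x(v)\ge 1/4\}$ is a vertex cut of weight at most $\sigma$.
\end{lemma}

\begin{proof}
Clearly $c(X')\le4\cost(x)\le\sigma$. For a non-terminal $v$, let $h(v)$ be the minimum $x$-length of a descent from $v$, not counting $v$ itself.

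\begin{claim}\label{cl:cheap}
Every non-terminal $v$ has $h(v)\le1/4$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:cheap}]
Suppose that $h(v)>1/4$. For $0<\rho\le1/4$, let
\[
Z_\rho=\{u\notin T: h(u)<\rho\le h(u)+x(u)\}.
\]
Then $v\notin Z_\rho$. Take any descent from $v$. Its last non-terminal has $h=0$, so it has a first vertex $u$ with $h(u)<\rho$, and $u\ne v$. The predecessor $u'$ of $u$ satisfies $\rho\le h(u')\le h(u)+x(u)$, hence $u\in Z_\rho$.

Thus $Z_\rho$ meets every descent from $v$, and $c(Z_\rho)>\sigma$ by Lemma~\ref{lem:descent}. A vertex $u$ belongs to $Z_\rho$ for a set of values $\rho$ of measure at most $x(u)$. Integrating over $\rho$ gives $\cost(x)>\sigma/4$, a contradiction.
\end{proof}

Label each terminal by its group. Label each non-terminal $v$ by the group in which a descent attaining $h(v)$ ends. Suppose that $G-X'$ has an edge $uv$, where $u$ has label $S$ and $v$ has another label. The vertices $u$ and $v$ are not both terminals. Joining their descents by the edge $uv$, with an empty descent for a terminal, gives a link of size at most $2r$ starting at $S$. Its $x$-length is a sum of at most four terms among $h(u),x(u),x(v),h(v)$, so it is less than $1$. This contradicts the hypothesis.

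Since $X'$ contains no terminal, it separates $S$ from the other groups.
\end{proof}

\section{Computation of Flows and Hypergraphs}\label{sec:hyper}

We fix $\eps=10^{-4}$ and $q=\lceil C\eps^{-4}\log n\rceil$, where $C$ is a sufficiently large constant. A grouping \emph{respects} a set $L\subseteq V$ if each group is contained in $L$ or disjoint from $L$. This section proves the following lemma. Its distributed implementation is given in Section~\ref{ss:impl}.

\begin{lemma}\label{lem:phase}
There is a procedure that, given a grouping with $\nu\ge2$ groups, either outputs a vertex cut of weight at most $\sigma$, or builds a random hypergraph $\cH$ whose nodes are the groups and in which some pins are marked. In the second case, the following hold w.h.p.
\begin{enumerate}
\item[(H1)] $\sum_{e\in\cH}(|e|-1)\ge(1+\eps)q\nu$.
\item[(H2)] Each hyperedge has at most one unmarked pin, and each group has at most $2q/\eps^2$ marked pins.
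\item[(H3)] Fix in advance $X\subseteq V\setminus T$ with $c(X)\le\lambda$, and a component $L$ of $G-X$ that the grouping respects. At most $q$ hyperedges contain both a group inside $L$ and a group outside $L$.
\end{enumerate}
\end{lemma}

\subsection{Flows along Short Routes}

An \emph{instance} is a directed acyclic graph with designated sources, which have no incoming arcs, and sinks, which have no outgoing arcs. A \emph{route} is a path from a source to a sink. Each node belongs to at most one \emph{resource}, and each source belongs to one. Resource $i$ has a capacity $u_i\ge1$.

Let $a_i(P)$ be the number of nodes of route $P$ that belong to resource $i$. A \emph{flow} $f$ gives a nonnegative value to each route, subject to $\sum_Pa_i(P)f(P)\le u_i$ for all $i$. Its \emph{value} is $\sum_Pf(P)$. For lengths $y_i\ge0$ on the resources, we write $y(P)=\sum_ia_i(P)y_i$.

\begin{lemma}\label{lem:flow}
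Suppose that routes have at most $h$ nodes. Let $M\ge3$ be an upper bound on $h$, on the number of routes, on the number of resources and on the capacities. One can compute a flow of some value $F$, and lengths $y$, such that
\[
y(P)\ge1\ \text{ for every route } P,\qquad\text{and}\qquad \sum_iu_iy_i\le(1+\eps)F .
\]
The computation has $\operatorname{poly}(h,\log M)$ iterations. Each consists of a forward and a backward pass over the arcs, a sum over the nodes of each resource, and $O(1)$ global sums or maxima. The flow is proportional to $e^{-y^\circ(P)}$ for some computed lengths $y^\circ$.
\end{lemma}

\begin{proof}
If there is no route, take $F=0$ and $y=0$. Otherwise let $\gamma=\eps/10$, $K=\ln M$, $\Lambda=K/\gamma$ and $\delta=\gamma/(2h\Lambda)$. For the current lengths $y$, define
\[
\Phi=\sum_Pe^{-y(P)},\qquad \rho_i=\frac1{u_i}\sum_Pa_i(P)e^{-y(P)},\qquad R=\max_i\rho_i .
\]
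The total weight $\sum e^{-y(P)}$ of the routes through a node is the product of a forward sum and a backward sum. So these quantities are computed with the operations in the statement.

We start with $y_i=M^{-3}$ for all $i$. While $\Phi>e^{-\Lambda}$, we multiply by $1+\delta$ every $y_i$ with $\rho_i\ge(1-\gamma)R$, and say that resource $i$ is \emph{raised}. In each iteration, $e^{-y(P)}/R$ is a flow of value $\Phi/R$. We return the best of these flows, and call its value $F$. We also return the final lengths divided by $\Lambda$. As $\Phi\le e^{-\Lambda}$ at the end, every route has returned length at least $1$.

\emph{Size of a step.} During the loop, $R\ge\Phi/\sum_iu_i\ge e^{-\Lambda}M^{-2}$, while $\rho_i\le M^2e^{-y_i}$. Hence a resource that is being raised has $y_i\le\Lambda+4K+1\le2\Lambda$. An iteration therefore increases the length of a route by at most $2h\Lambda\delta=\gamma$.

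\emph{Cost.} Let $\Delta y_i$ be the increments of one iteration, and let $\Delta=\sum_iu_i\Delta y_i$. Since $e^{-a}\le1-(1-\gamma)a$ for $0\le a\le\gamma$, the iteration decreases $\Phi$ by at least
\[
(1-\gamma)\sum_iu_i\rho_i\Delta y_i\ge(1-\gamma)^2R\Delta .
\]
So it decreases $\ln\Phi$ by at least $(1-\gamma)^2\Delta/F$. In total, $\ln\Phi$ decreases by at most $K+\Lambda+\gamma$. Moreover $R\le h\Phi$ gives $F\ge1/M$, so the initial value of $\sum_iu_iy_i$ is at most $F$. The returned lengths thus cost at most
\[
\frac{F}{\Lambda}\Big(1+\frac{K+\Lambda+\gamma}{(1-\gamma)^2}\Big)\le F\Big(\gamma+\frac{1+2\gamma}{(1-\gamma)^2}\Big)\le(1+0.6\eps)F .
\]

\emph{Number of iterations.} No $\rho_i$ ever increases. Consider a run of consecutive iterations at the end of which $R$ is still at least $1-\gamma/2$ times its value at the start of the run. The resource attaining $R$ in the last of these iterations is raised in all of them. Its length is between $M^{-3}$ and $2\Lambda$ whenever it is raised, so the run has $O(\log(\Lambda M)/\delta)$ iterations. Since $R$ stays between $e^{-\Lambda}M^{-2}$ and $M^2$, the whole loop is covered by $O(\Lambda/\gamma)$ such runs.
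\end{proof}

\begin{remark}
In our instances $h=O(\log n)$ and $M=n^{O(\log n)}$, while the number of nodes and the capacities are polynomial in $n$. The sums and products above involve only nonnegative numbers. Floating-point numbers of $O(\log n)$ bits therefore give relative error $n^{-a}$, for any constant $a$. The slack in the last two paragraphs of the proof absorbs this error. It also allows us to round the returned lengths up to multiples of $1/\operatorname{poly}(n)$, because $F\ge1/h$. Similarly, the random choices below can be made up to total variation distance $n^{-a}$. We ignore these errors from now on.
\end{remark}

The procedure of Lemma~\ref{lem:phase} uses the parameters
\[
g=(1+\eps)^3\lambda,\qquad g'=\frac{1+\eps}{1-\eps}\,g,\qquad d=\frac g{\eps^2},\qquad p=\frac q{(1+\eps)\lambda}.
\]
Thus $pg=(1+\eps)^2q$, and $pd+\eps q/4\le2q/\eps^2$.

\subsection{The First Flow: Links}\label{ss:first}

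Each group is identified by the smallest identifier of its terminals. For each bit position $b$ and each $\beta\in\{0,1\}$, we build the following acyclic graph.
\begin{itemize}
\item The sources are copies of the terminals whose group identifier has $b$th bit $\beta$. The sinks are copies of the other terminals.
\item There are layers $1,\dots,4r$, each containing a copy of every non-terminal.
\item Arcs follow the edges of $G$. They go from the sources to layer $1$, from each layer to the next, and from each layer to the sinks.
\end{itemize}
The first instance is the disjoint union of these graphs. Every route is a link of size at most $4r$, and every such link occurs as a route. Each non-terminal $v$ is a resource of capacity $c(v)$, containing all its copies. Each group is a resource of capacity $d$, containing the source copies of its terminals.

Apply Lemma~\ref{lem:flow}, and let $F$ be the value of the flow $f$. If $F\ge g\nu$, we build $\cH$ as follows. We sample each route $P$ a Poisson number of times, with mean $pf(P)$, independently. Each sample is a hyperedge, formed by the two groups at its ends. Its pin at the starting group is marked.

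\begin{claim}\label{cl:first}
If $F\ge g\nu$, then \textup{(H1)}, \textup{(H2)} and \textup{(H3)} hold w.h.p.
\end{claim}

\begin{proof}
The number of marked pins of a group is Poisson with mean at most $pd$. By Fact~\ref{fact:poisson}, w.h.p.\ it is within $\eps q/4$ of its mean, for every group. This gives (H2). It also shows that the number of hyperedges is at least $pF-\eps q\nu/4\ge(1+\eps)q\nu$, which is (H1).

A link with exactly one end in $L$ visits $X$. The flow on the routes that visit $X$ is at most $c(X)\le\lambda$. So the number of their samples is Poisson with mean at most $p\lambda=q/(1+\eps)$, and w.h.p.\ it is at most $q$.
\end{proof}

\subsection{Hubs and Territories}

Assume now that $F<g\nu$. Lemma~\ref{lem:flow} gives lengths $y(v)$ for the non-terminals and $z(S)$ for the groups, with
\[
\cost(y)+d\sum_Sz(S)\le(1+\eps)g\nu .
\]
Call a group $S$ \emph{free} if $z(S)\le\eps$. At most $(1+\eps)g\nu/(\eps d)\le2\eps\nu$ groups are not free. We divide $y$ by $1-\eps$. After this, $\cost(y)\le g'\nu$, and
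\begin{equation}\label{eq:free}
\text{every link of size at most $4r$ starting at a free group has $y$-length at least $1$.}
\end{equation}

\begin{definition}
A \emph{hub} is a non-terminal $v$ with $y(v)\ge1/4$. The \emph{territory} $U_S$ of a free group $S$ is the set of vertices $v_j$ that end a walk $t,v_1,\dots,v_j$ of $y$-length less than $1/2$, where $t\in S$, $1\le j\le2r$, and no $v_i$ is a terminal or a hub.
\end{definition}

Let $Y$ be the set of hubs. Then $c(Y)\le4g'\nu$. The territories are pairwise disjoint: a common vertex of two territories would give a link of size less than $4r$ and $y$-length less than $1$, contradicting~\eqref{eq:free}.

\subsection{The Second Flow: from Groups to Hubs}\label{ss:second}

The second instance contains the following acyclic graph for each free group $S$.
\begin{itemize}
\item The sources are copies of the terminals of $S$.
\item There are layers $1,\dots,2r$, each containing a copy of $U_S$.
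\item There is a sink $(S,v)$ for each hub $v$ that has a neighbor in $S\cup U_S$.
\item Arcs follow the edges of $G$. They go from the sources to layer $1$, from each layer to the next, and from the sources and all layers to the sinks.
\end{itemize}
Each vertex $u$ of a territory is a resource of capacity $c(u)$, containing all its copies. Each free group is a resource of capacity $d$, containing its sources. Finally, each sink $(S,v)$ is a resource of its own, with capacity $c(v)$. In particular, different groups do not compete for a hub.

Apply Lemma~\ref{lem:flow}. Let $F'$ be the value of the flow, and let $f(S,v)\le c(v)$ be the amount that ends at $(S,v)$. We set $f(S,v)=0$ if there is no such sink.

\begin{claim}\label{cl:cut}
If $F'<5g'\nu$, we can find a vertex cut of weight at most $\sigma$.
\end{claim}

\begin{proof}
Denote the lengths of the second instance by $y'(u)$, $y'(S,v)$ and $z'(S)$. Their total cost is at most $5(1+\eps)g'\nu$. So at most $5(1+\eps)g'\nu/(\eps d)\le6\eps\nu$ free groups have $z'(S)>\eps$. Call the other free groups \emph{candidates}. There are at least $(1-8\eps)\nu$ of them.

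For a candidate $S$, define
\[
x_S(u)=\frac{y'(u)}{1-\eps}+4y(u)\quad(u\in U_S),\qquad\qquad x_S(v)=\frac{y'(S,v)}{1-\eps}\quad\text{(for each sink $(S,v)$)},
\]
and $x_S=0$ elsewhere. Take a link $t,v_1,\dots,v_j,t'$ starting at $S$, with $j\le2r$. We check that its $x_S$-length is at least $1$. If all $v_i$ lie in $U_S$, this follows from~\eqref{eq:free}. Otherwise, let $v_i$ be the first of them outside $U_S$.
\begin{itemize}
\item If $v_i$ is a hub, then $t,v_1,\dots,v_{i-1},(S,v_i)$ is a route of the second instance. The lengths $y'$ along it add up to at least $1-z'(S)\ge1-\eps$.
\item If $v_i$ is not a hub, then $t,v_1,\dots,v_i$ has $y$-length at least $1/2$, by the definition of $U_S$. As $y(v_i)<1/4$, the vertices $v_1,\dots,v_{i-1}$ of $U_S$ have total $y$-length above $1/4$.
\end{itemize}
In both cases the $x_S$-length is at least $1$.

The territories are disjoint, and each sink belongs to one group. Hence
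\[
\sum_{S}\cost(x_S)\le\Big(\frac{5(1+\eps)}{1-\eps}+4\Big)g'\nu ,
\]
where the sum is over the candidates. The cheapest candidate therefore satisfies
\[
\cost(x_S)\le\Big(\frac{5(1+\eps)}{1-\eps}+4\Big)\frac{g'}{1-8\eps}<9.1\lambda=\frac\sigma4 .
\]
We apply Lemma~\ref{lem:round} to it.
\end{proof}

If $F'\ge5g'\nu$, we build $\cH$ as follows. Each hub $v$ creates a Poisson number of hyperedges, with mean $pc(v)$. Each of them contains each group $S$ with probability $f(S,v)/c(v)$. All these choices are independent, and all pins are marked.

\begin{claim}\label{cl:second}
If $F'\ge5g'\nu$, then \textup{(H1)}, \textup{(H2)} and \textup{(H3)} hold w.h.p.
\end{claim}

\begin{proof}
The number of pins of a group $S$ is Poisson with mean $p\sum_vf(S,v)\le pd$. W.h.p.\ it is within $\eps q/4$ of its mean for every $S$, which gives (H2). The number of hyperedges is Poisson with mean $pc(Y)\le4pg'\nu\le5q\nu$, and w.h.p.\ it exceeds its mean by at most $\eps q\nu/4$. So
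\[
\sum_e(|e|-1)\ge pF'-pc(Y)-\eps q\nu/2\ge pg'\nu-\eps q\nu/2\ge(1+\eps)q\nu ,
\]
which is (H1).

For (H3), call a pair $(S,v)$ with $v\in Y\setminus X$ \emph{separated} if exactly one of $S\subseteq L$ and $v\in L$ holds. Every route ending at a separated pair visits $X$. It does so at a vertex of a territory, since it starts at a terminal and ends outside $X$. Territories contain no hubs, so the capacity constraints give
\[
\sum_{(S,v)\text{ separated}}f(S,v)\le c(X\setminus Y).
\]
A hyperedge counted in (H3) is either created by a hub in $X$, or created by a hub $v\notin X$ and contains a group $S$ with $(S,v)$ separated. The number of hyperedges of these two kinds is Poisson, with mean at most $pc(X\cap Y)+pc(X\setminus Y)\le p\lambda=q/(1+\eps)$. W.h.p.\ it is at most $q$.
\end{proof}

Claims~\ref{cl:first}, \ref{cl:cut} and~\ref{cl:second} cover all cases, and they prove Lemma~\ref{lem:phase}.

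\section{Merging the Groups}\label{sec:merge}

\subsection{Peeling a Hypergraph}

A \emph{peeling step} first discards the hyperedges with fewer than two nodes. It then does the following in each connected component.
\begin{enumerate}
\item Choose a root node, and any spanning tree of the bipartite graph of incidences between nodes and hyperedges.
\item Order the hyperedges by their depth in this tree, breaking ties by identifier.
\item Simultaneously, remove every node other than the root from the first hyperedge that contains it.
\end{enumerate}

\begin{lemma}\label{lem:peel}
Let $(A,B)$ be a bipartition of the nodes. If some hyperedge crosses $(A,B)$, a peeling step decreases the number of crossing hyperedges by at least one.
\end{lemma}

\begin{proof}
Removing pins creates no crossing hyperedge. Take a component that contains a crossing hyperedge, and assume by symmetry that its root is in $A$. Let $e$ be the first hyperedge of this component that contains a node of $B$.

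The parent of $e$ in the tree is a node of $e$. This node is the root, or it belongs to a hyperedge of smaller depth. In both cases it is in $A$, so $e$ is crossing. For every node of $e\cap B$, the first hyperedge containing it is $e$. All these nodes are removed from $e$, which is no longer crossing after the step.
\end{proof}

A \emph{phase} runs the procedure of Lemma~\ref{lem:phase}. If it finds a cut, the trial outputs this cut and ends. Otherwise we apply $q$ peeling steps to $\cH$, and merge the groups in each connected component of the result. This gives a new grouping.

\begin{lemma}\label{lem:merge}
If \textup{(H1)} and \textup{(H2)} hold, the new grouping has at most $(1-\eps^3/4)\nu$ groups. If \textup{(H3)} holds for $L$, the new grouping respects $L$.
\end{lemma}

\begin{proof}
A peeling step decreases $\sum_e\max\{|e|-1,0\}$ by at most $\nu$. By (H1), this sum is at least $\eps q\nu$ after $q$ steps. By (H2), a remaining hyperedge $e$ has at least $|e|-1$ marked pins. So the remaining hyperedges with at least two nodes have at least $\eps q\nu$ marked pins in total. Each group has at most $2q/\eps^2$ marked pins, hence at least $\eps^3\nu/2$ groups are merged with another group. The first statement follows.

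For the second one, apply Lemma~\ref{lem:peel} to the groups inside and outside $L$. After $q$ steps, no hyperedge crosses this bipartition.
\end{proof}

The trial starts from the grouping formed by the connected components of $G[T]$, and repeats phases. It stops with no output if only one group remains, or after $\lceil4\eps^{-3}\ln n\rceil+1$ phases.

\subsection{Distributed Implementation}\label{ss:impl}

Light neighborhoods and terminals are handled with $O(r)$ exchanges between neighbors and $O(1)$ global aggregates. For the phases, the main issue is that a group need not be connected in $G$. We connect it in the layered graph $G^j$, with $j=\tO(1)$.

\paragraph{Bodies.} We maintain, for each group, a connected subgraph of $G^j$ called its \emph{body}. The bodies are vertex-disjoint, and the body of $S$ contains the first copy of each terminal of $S$. Initially the bodies are the components of $G[T]$. By Proposition~\ref{prop:tools}, all groups can aggregate values over their bodies simultaneously. In particular, they can compute their identifiers.

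\paragraph{Flows.} Each node of an instance is simulated by the vertex of $G$ that it copies, and the sink $(S,v)$ is simulated by $v$. Each edge of $G$ carries $\tO(1)$ arcs. This also holds at a hub that simulates many sinks, because each of its neighbors belongs to at most one set $S\cup U_S$. So a pass over the arcs takes $\tO(1)$ rounds. The sum over a resource is local, except for groups, where it is an aggregation over the body. Each use of Lemma~\ref{lem:flow} thus takes $\tO(D+\sqrt n)$ rounds.

\paragraph{Territories.} We run $2r$ steps of the Bellman--Ford algorithm from all free groups at once. We avoid hubs and terminals, and discard walks of $y$-length at least $1/2$. Since territories are disjoint, each vertex hears of at most one group.

The prefixes of a walk that defines a vertex of $U_S$ also end in $U_S$. So we can attach a fresh copy of $U_S$ to the body of $S$, and the body stays connected. A hub $v$ communicates with $S$ through one chosen neighbor in $S\cup U_S$. The values $\cost(x_S)$ are now aggregates over bodies, and the cheapest candidate is found by a global minimum.

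\paragraph{Hyperedges.} The first flow is proportional to $e^{-y^\circ(P)}$, so it can be sampled with tokens. Each source creates a Poisson number of tokens, whose mean is $p$ times the flow leaving it. A token moves to an out-neighbor chosen with probability proportional to the total weight of the paths from that node to a sink. This produces independent Poisson samples of the routes, as required in Section~\ref{ss:first}. The hyperedges of Section~\ref{ss:second} are created locally by the hubs.

A non-terminal has weight less than $8\lambda$. So w.h.p.\ it is visited by at most $9q$ tokens, and creates at most $9q$ hyperedges. If one of these bounds fails, the trial stops with no output.

We represent a sampled link by a path of fresh copies of its non-terminals, and a hyperedge created by a hub by one fresh copy of that hub. Each pin is represented by one edge of $G^j$ between such a representative and a body. A phase uses $O(qr)$ fresh copies of each vertex, so $j=\tO(1)$ is enough for the whole trial.

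\paragraph{Peeling.} Give weight $0$ to the edges inside bodies and representatives, and weight $1$ to the remaining pins. After contracting its edges of weight $0$, a minimum spanning forest of this subgraph becomes a spanning forest of the incidence graph. We root each tree at a vertex of a body. The depth of a hyperedge is then the weight of the path from its representative to the root. Each group finds its first hyperedge by taking a minimum over its body. A peeling step thus needs $O(1)$ calls to Proposition~\ref{prop:tools}.

After the last step, we discard the hyperedges with fewer than two nodes. The new bodies are the connected components formed by the old bodies, the remaining representatives and the remaining pins.

\medskip
Altogether, a trial consists of $\tO(1)$ exchanges between neighbors and $\tO(1)$ calls to Proposition~\ref{prop:tools} on $G^j$.

\subsection{Wrap-up}

\begin{proof}[Proof of Proposition~\ref{prop:trial}]
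The number of rounds was bounded in Section~\ref{ss:impl}. An output is either a neighborhood of weight at most $40.4\lambda$, or a cut of weight at most $\sigma$ given by Lemma~\ref{lem:phase}.

Suppose that $\kappa\le\lambda$. Fix a minimum vertex cut $X$ and a component $L$ of $G-X$. No universal vertex weighs more than $\lambda$. So, unless the trial outputs a neighborhood, it goes on to sample terminals. By Lemma~\ref{lem:avoid}, with probability at least $0.38$ we have $A_r=\emptyset$ and $T\cap X=\emptyset$. Assume that this happens.

By Lemma~\ref{lem:descent} with $Z=X$, every component of $G-X$ contains a terminal. Hence any grouping that respects $L$ has at least two groups. The initial grouping respects $L$, because its groups are connected in $G-X$.

Except with probability $0.01$, in every phase that builds a hypergraph, the properties (H1), (H2) and (H3) and the bounds $9q$ of Section~\ref{ss:impl} all hold. By Lemma~\ref{lem:merge}, every grouping then respects $L$, and each phase that finds no cut multiplies the number of groups by at most $1-\eps^3/4$. This cannot happen $\lceil4\eps^{-3}\ln n\rceil$ times while two groups remain. So some phase outputs a cut, and the trial succeeds with probability at least $0.37>1/3$.
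\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each power $\lambda$ of $1.01$ between $1$ and $1.01\,c(V)$, run $\Theta(\log n)$ independent trials. Output the lightest cut found. There are $O(\log^2n)$ trials in total. One value of $\lambda$ satisfies $\kappa\le\lambda<1.01\kappa$. W.h.p.\ one of its trials outputs a cut, whose weight is at most $40.4\cdot1.01\,\kappa<41\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pram}]
The graph $G^j$ and the two flow instances have size $\tO(m)$. A hub $v$ makes $O(q\deg(v))$ random choices, and there are $\tO(n)$ token moves per phase. Each exchange between neighbors and each task of Proposition~\ref{prop:tools} takes $\tO(m)$ work and polylogarithmic depth, and there are $\tO(1)$ of them.
\end{proof}

\section{A Lower Bound for Weighted Networks}\label{sec:lower}

Das Sarma et al.~\cite{DHK12} prove the following. There are networks $G$ with $n$ vertices, $m=O(n)$ edges and diameter $O(\log n)$, on which deciding whether a given set $H$ of edges forms a connected spanning subgraph takes $\tilde\Omega(\sqrt n)$ rounds. This holds for randomized algorithms with a small enough constant error probability.

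\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Given $G$ and $H$, subdivide every edge of $G$ once. The new vertex is simulated by one endpoint of its edge. The resulting network has $O(n)$ vertices and diameter $O(\log n)$, and $G$ simulates it with constant overhead. Give weight $1$ to the vertices that subdivide edges outside $H$, and weight $W=\lceil\alpha m\rceil+1$ to all other vertices.

If $(V,H)$ is disconnected, the vertices of weight $1$ form a cut, so $\kappa\le m$. If $(V,H)$ is connected, no set of vertices of weight $1$ is a cut, so $\kappa\ge W$. Hence an $\alpha$-approximate cut weighs less than $W$ exactly when $(V,H)$ is disconnected. Its weight can be computed in $O(\log n)$ further rounds.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that a minimum-weight vertex cut can be approximated within a constant factor in $\tO(D+\sqrt n)$ rounds of \CONGEST, and that the weighted problem needs $\tilde\Omega(\sqrt n)$ rounds. The algorithm never routes flow along long paths. All global work is undirected connectivity and aggregation on contracted pieces.

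The main remaining question is whether the ratio can be lowered to $1+\eps$ in the same number of rounds. Better constants in our analysis will not be enough, since the merging step only sees cuts around single groups, and already on a cycle it loses a factor $2$.

Two other questions are natural. Our lower bound uses weights, and we do not know the right complexity of constant-factor approximation in unweighted networks. We also do not know how to approximate a minimum $(s,t)$-vertex cut within the same bounds. A light neighborhood does not solve that problem, so inequality~\eqref{eq:degree} is no longer available.

\begin{thebibliography}{99}\small

\bibitem{BJMY25} J.~Blikstad, Y.~Jiang, S.~Mukhopadhyay, S.~Yingchareonthawornchai. Global vs.\ s-t vertex connectivity beyond sequential: almost-perfect reductions and near-optimal separations. STOC 2025.

\bibitem{CGK14} K.~Censor-Hillel, M.~Ghaffari, F.~Kuhn. Distributed connectivity decomposition. PODC 2014.

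\bibitem{CX18} C.~Chekuri, C.~Xu. Minimum cuts and sparsification in hypergraphs. \emph{SIAM J. Comput.}, 2018.

\bibitem{CKLPGS22} L.~Chen, R.~Kyng, Y.~P.~Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.

\bibitem{CKT93} J.~Cheriyan, M.-Y.~Kao, R.~Thurimella. Scan-first search and sparse certificates: an improved parallel algorithm for $k$-vertex connectivity. \emph{SIAM J. Comput.}, 1993.

\bibitem{CK08} J.~Chuzhoy, S.~Khanna. Algorithms for single-source vertex connectivity. FOCS 2008.

\bibitem{DHK12} A.~Das Sarma, S.~Holzer, L.~Kor, A.~Korman, D.~Nanongkai, G.~Pandurangan, D.~Peleg, R.~Wattenhofer. Distributed verification and hardness of distributed approximation. \emph{SIAM J. Comput.}, 2012.

\bibitem{DEMN21} M.~Dory, Y.~Efron, S.~Mukhopadhyay, D.~Nanongkai. Distributed weighted min-cut in nearly-optimal time. STOC 2021.

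\bibitem{GVY04} N.~Garg, V.~V.~Vazirani, M.~Yannakakis. Multiway cuts in node weighted graphs. \emph{J. Algorithms}, 2004.

\bibitem{GH16} M.~Ghaffari, B.~Haeupler. Distributed algorithms for planar networks II: low-congestion shortcuts, MST, and min-cut. SODA 2016.

\bibitem{GK13} M.~Ghaffari, F.~Kuhn. Distributed minimum cut approximation. DISC 2013.

\bibitem{GZ22} M.~Ghaffari, G.~Zuzic. Universally-optimal distributed exact min-cut. PODC 2022.

\bibitem{HHS23} B.~Haeupler, D.~E.~Hershkowitz, T.~Saranurak. Maximum length-constrained flows and disjoint paths: distributed, deterministic, and fast. STOC 2023.

\bibitem{HHW18} B.~Haeupler, D.~E.~Hershkowitz, D.~Wajc. Round- and message-optimal distributed graph algorithms. PODC 2018.

\bibitem{HJLSW25} B.~Haeupler, Y.~Jiang, Y.~Long, T.~Saranurak, S.~Wang. Parallel $(1+\epsilon)$-approximate multi-commodity min-cost flow in almost optimal depth and work. FOCS 2025.

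\bibitem{J92} J.~J\'aJ\'a. \emph{An Introduction to Parallel Algorithms}. Addison-Wesley, 1992.

\bibitem{JLMT} B.~Jauregui, J.~Li, P.~Montealegre, I.~Todinca. Distributed treewidth computation and Courcelle's theorem in the CONGEST model. arXiv:1805.10708.

\bibitem{JM23} Y.~Jiang, S.~Mukhopadhyay. Finding a small vertex cut on distributed networks. STOC 2023. arXiv:2302.11651.

\bibitem{JY25} Y.~Jiang, C.~Yun. Parallel small vertex connectivity in near-linear work and polylogarithmic depth. arXiv preprint, 2025.

\bibitem{K99} D.~R.~Karger. Random sampling in cut, flow, and network design problems. \emph{Math. Oper. Res.}, 1999.

\bibitem{KS91} S.~Khuller, B.~Schieber. Efficient parallel algorithms for testing $k$-connectivity and finding disjoint $s$-$t$ paths in graphs. \emph{SIAM J. Comput.}, 1991.

\bibitem{LNPSY21} J.~Li, D.~Nanongkai, D.~Panigrahi, T.~Saranurak, S.~Yingchareonthawornchai. Vertex connectivity in poly-logarithmic max-flows. STOC 2021.

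\bibitem{LN93} M.~Luby, N.~Nisan. A parallel approximation algorithm for positive linear programming. STOC 1993.

\bibitem{M93} D.~W.~Matula. A linear time $2+\epsilon$ approximation algorithm for edge connectivity. SODA 1993.

\bibitem{NI92} H.~Nagamochi, T.~Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. \emph{Algorithmica}, 1992.

\bibitem{PP22} M.~Parter, A.~Petruschka. Near-optimal distributed computation of small vertex cuts. DISC 2022. arXiv:2211.09415.

\bibitem{Q25} K.~Quanrud. Approximating directed connectivity in almost-linear time. arXiv preprint, 2025.

\bibitem{Y01} N.~E.~Young. Sequential and parallel algorithms for mixed packing and covering. FOCS 2001.

\end{thebibliography}
\end{document}
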